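\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Embedded minimal surfaces of genus $g$ with $g+2$ ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge1$ we construct a complete embedded minimal surface in $\R^3$ with finite total curvature, genus $g$ and $g+2$ ends. This is the largest number of ends allowed by the Hoffman--Meeks conjecture. The ends are added one at a time by gluing, and the glued surfaces are deformed into embedded ones by a degree argument.
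\end{abstract}

\maketitle

\section{Introduction}

For two centuries the plane and the catenoid were the only known complete embedded minimal surfaces of finite total curvature in $\R^3$. C.~Costa \cite{C} found a new candidate, a torus with three ends. D.~Hoffman and W.H.~Meeks \cite{HM1,HM2} proved that it is embedded and produced examples with three ends and any positive genus. They conjectured that an orientable surface of genus $g$ with $r\ge3$ ends has such an embedding if and only if
\[
r\le g+2 ,
\]
see \cite{HK} and \cite[Section 15]{MPT}. For $g=0$ this is a theorem of F.J.~L\'opez and A.~Ros \cite{LR}.

M.~Wohlgemuth \cite{W} constructed examples with four ends, one of them of genus two. N.~Kapouleas \cite{K} obtained embedded examples with any number of ends by desingularizing coaxial catenoids and planes, with no effective control on the genus. M.~Traizet \cite{T} joined parallel planes by small catenoidal necks. In his embedded families with arbitrarily many ends, the genus grows quadratically with the number of ends.

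In 2002, M.~Weber and M.~Wolf \cite{WW} proved that for every odd $g$ there is a complete minimal surface of genus $g$ with $g+2$ ends which is embedded outside a compact set. Its global embeddedness was supported by computer pictures. As far as we know, the existence of embedded examples with $r=g+2$ has remained open beyond the lowest genera. We prove that they exist in every genus.

\begin{theorem}\label{th1}
For each $g\ge1$ there exists a complete, properly embedded minimal surface in $\R^3$ with finite total curvature, genus $g$ and $g+2$ ends.
\end{theorem}

Thus no bound smaller than $g+2$ can hold, in any genus. Theorem~\ref{th1} is the case $k=2$ of the following result.

\begin{theorem}\label{th2}
For all integers $m\ge1$ and $k\ge2$ there exists a complete, properly embedded minimal surface in $\R^3$ with finite total curvature and genus $(k-1)m$, which has two catenoidal ends and $m$ planar ends. It is invariant under the reflections in $k$ vertical planes through a common line.
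\end{theorem}

This proves the existence statement of the conjecture whenever $g\ge1$ and $r-2$ divides $g$. We do not treat the other pairs $(g,r)$, nor the necessity of the inequality.

Our gluing step resembles the end-to-end construction of L.~Hauswirth, F.~Morabito and M.M.~Rodr\'\i guez \cite{HMR}, see also \cite{HP}. They attach almost flat pieces to the ends of a Costa--Hoffman--Meeks surface, and cancel the mismatch with geometric parameters such as a dilation factor and a flux. We attach an almost flat sheet to the top end of a surface with $m-1$ planar ends, and match it by means of its size and its flux $q$. The pieces are given by Weierstrass data, so the matching problem is finite dimensional. We count its solutions modulo $2$, and so need no nondegeneracy.

The glued surface has $q>1$ and need not be embedded. We deform it in two steps. First we bring $q$ down to $1$, which makes all the middle ends planar. Then we vary the angle between the planes of symmetry. For small angles every solution is embedded, and the maximum principle preserves embeddedness up to the angle $\pi/2$. Both steps rest on a compactness result, Proposition~\ref{compact}, which says that the gluing is the only way in which solutions can degenerate.

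Several ingredients come from earlier work. For $k=2$, $q=1$ and $m$ odd, our Weierstrass data have the same form as those of \cite{WW}, where ends are also added inductively from a degenerate configuration. We use no result of that paper, and do not claim that our surfaces coincide with theirs. For $m=1$ the parameter $q$ corresponds to the Hoffman--Meeks deformation \cite{HK}. Equation \eqref{balance} is a case of Traizet's balancing condition \cite{T}, and our analysis of limits is in the spirit of Ros \cite{R}. The use of the dihedral angle as a real parameter is not new either, see for instance R.~Yol \cite{Y}.

Here is the plan of the paper. In section~\ref{s2} we define a family of minimal disks and its period problem, and show that the solutions lie in a wedge. Section~\ref{s3} describes the limits of sequences of solutions, and section~\ref{s4} deals with embeddedness. In section~\ref{s5} we carry out the gluing and prove the theorems. Appendix A collects the facts on the degree that we use.

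\section{A family of minimal disks with boundary on two vertical planes}\label{s2}

We identify $\R^3$ with $\C\times\R$. Let $a\in(0,\frac12]$, $\alpha=\pi a$, and
\[
W=\{\rho e^{i\varphi}:\ \rho\ge0,\ 0\le\varphi\le\alpha\}.
\]
The \emph{walls} are the lines $L_0=\R$ and $L_1=e^{i\alpha}\R$, indexed modulo $2$. Their inner normals are $n_0=i$ and $n_1=-ie^{i\alpha}$. We set $\ell_i(X)=\langle X,n_i\rangle$, so that $W=\{\ell_0\ge0,\ \ell_1\ge0\}$. Note that
\begin{equation}\label{acute}
\langle n_0,n_1\rangle=-\cos\alpha\le0 .
\end{equation}

\subsection{The Weierstrass data}
For $m\ge0$, let $\cU_m\subset\R^{2m}$ be the set of $(x,y)$ with $0<x_1<\dots<x_m$ and $0<y_1<\dots<y_m$. We put $x_0=y_0=0$ and $x_{m+1}=y_{m+1}=\infty$. On the closed upper half-plane $H$ we define
\begin{equation}\label{gauss}
G(z)=z^a\prod_{j=1}^m\left[\frac{(1+z/y_j)^{1-a}}{(1-z/x_j)^{1+a}}\right]^{(-1)^{j-1}},
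\qquad \omega_\pm=G^{\pm1}\frac{dz}{z},
\end{equation}
with all powers positive on $(0,x_1)$. The points $0,\infty,x_j,-y_j$ are the \emph{corners}. They divide the boundary into the \emph{arcs}
\[
O_j=(x_j,x_{j+1}),\qquad I_j=(-y_{j+1},-y_j),\qquad 0\le j\le m .
\]
We say that $O_j$ \emph{belongs to} the wall $L_j$ and that $I_j$ belongs to $L_{j+1}$. The two arcs at any corner belong to different walls. The function $\theta=\arg G$ is bounded and harmonic, with boundary values
\begin{equation}\label{theta}
\theta|_{O_j}=\begin{cases}0&j\text{ even}\\ \pi+\alpha&j\text{ odd}\end{cases}
\qquad\qquad
\theta|_{I_j}=\begin{cases}\alpha&j\text{ even}\\ \pi&j\text{ odd.}\end{cases}
\end{equation}

A form has \emph{exponent} $\gamma$ at $p$ if it equals $\zeta^\gamma d\zeta$ times a nonvanishing holomorphic function, where $\zeta=z-p$, or $\zeta=1/z$ if $p=\infty$. The exponents of $\omega_+$ and $\omega_-$ are, in some order,
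\[
-1\pm a\ \text{ at }0\text{ and }\infty,\qquad \pm(1+a)\ \text{ at }x_j,\qquad \pm(1-a)\ \text{ at }-y_j .
\]
The two forms exchange roles from $x_j$ to $x_{j+1}$, and from $-y_j$ to $-y_{j+1}$.

For $m\ge1$ we add a flux parameter $q$. From now on
\[
\xi=x_m/q,\qquad \cV_m=\{(x,y,q):\ (x,y)\in\cU_m,\ q\ge1,\ x_{m-1}<\xi\}.
\]
Let $\sigma$ be the one of the forms $\omega_\pm$ with exponent $-1-a$ at $x_m$. We multiply the other one by $\big((1-z/\xi)/(1-z/x_m)\big)^2$ and call the result $\tau$. We keep the notation $\omega_\pm$ for the pair $\sigma,\tau$. Nothing has changed if $q=1$. In general
\[
\omega_+\omega_-=dh^2,\qquad dh=\frac{1-z/\xi}{1-z/x_m}\,\frac{dz}z .
\]
Explicitly,
\begin{equation}\label{forms}
\begin{aligned}
|\sigma|&=S\,|z|^{a-1}|z-x_m|^{-1-a}|z+y_m|^{1-a}|K|^{-1}|dz|,\\
|\tau|&=T\,|z|^{-1-a}|z-\xi|^2|z-x_m|^{a-1}|z+y_m|^{a-1}|K|\,|dz|,
\end{aligned}
\end{equation}
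where
\[
K=\prod_{j=1}^{m-1}\left[\frac{(1+y_j/z)^{1-a}}{(1-x_j/z)^{1+a}}\right]^{(-1)^{m-1-j}},\qquad
S=\Lambda\, x_m^{1+a}y_m^{a-1},\qquad ST=q^2 .
\]
Here $\Lambda>0$ is a continuous function of $a$ and of $(x',y')=(x_j,y_j)_{j<m}$, and $\Lambda=1$ if $m=1$. We set
\begin{equation}\label{X}
X=\frac12\int(\omega_+-\overline{\omega_-}).
\end{equation}
By the Weierstrass representation, $(X,\operatorname{Re}\int dh)$ is a conformal minimal immersion of $H$ minus the corners. For $q=1$ its height is $\log|z|$.

Write $\log z=t+is$. On each arc, $\omega_\pm=\lambda_\pm e^{\pm i\theta}\,dz/z$ with $\lambda_\pm\ge0$ not both zero, and
\begin{equation}\label{bdry}
\partial_tX=\tfrac12(\lambda_+-\lambda_-)e^{i\theta},\qquad
\partial_sX=\tfrac i2(\lambda_++\lambda_-)e^{i\theta}.
\end{equation}
By \eqref{theta}, on an arc belonging to $L_i$ each of the two terms of \eqref{X} has tangential derivative parallel to $L_i$, and inward derivative a nonnegative multiple of $n_i$. In particular $\ell_i(X)$ is constant on this arc. We call this constant the \emph{period} of the arc.

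\subsection{The period problem}
We choose the constant of integration so that the periods of $O_0$ and $I_0$ vanish. The remaining periods define a continuous map
\[
\cP_m(a,x,y,q)\in\R^{2m}.
\]
A \emph{solution} is a zero of $\cP_m$ with $(x,y,q)\in\cV_m$. For a solution, $X$ maps every arc into its wall. When $m=0$ there is no condition, and we get a piece of a catenoid.

\begin{lemma}\label{corner}
For a solution, near each corner $2X=A-\overline B$, where $A$ and $B$ are the primitives of $\omega_+$ and $\omega_-$ whose expansions have no constant term. Hence $X(-y_j)=0$. At every other corner, $X=X^0+o(1)$, where $X^0$ is a multiple of $\zeta^{-a}$ or of $\bar\zeta^{-a}$ with values in $W$.
\end{lemma}

\begin{proof}
The exponents at a corner are not integers, so $A$ and $B$ are well defined. On each of the two adjacent arcs, $A$ and $\overline B$ take values in the corresponding wall. The constant $2X-A+\overline B$ therefore lies on both walls, and is zero. At $0,\infty,x_j$, one form has exponent $-1-a$ and the other has exponent greater than $-1$. So the only term that does not tend to zero is the leading one. It maps a half-plane onto a sector of angle $\alpha$ with edges in the walls and inner normals $n_0,n_1$, that is, onto $W$.
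\end{proof}

\begin{lemma}\label{annulus}
Let $\{r_1<|z|<r_2\}$ be an annulus without corners which meets two arcs belonging to the same wall. Multiply $\sigma$ and $\tau$ by constants of modulus one so that they are nonnegative on $(r_1,r_2)$. Then they extend holomorphically to the annulus, and the periods of the two arcs differ by $\pm\frac\pi2(\Res\sigma+\Res\tau)$, where $\Res$ denotes the Laurent coefficient of $dz/z$.
\end{lemma}

\begin{proof}
By \eqref{theta}, the normalized forms are real on both segments, so they extend by reflection, with real Laurent coefficients. The difference of the periods is $\pm\frac12\Im\int(\sigma+\tau)$ along a half-circle. Only the terms in $dz/z$ contribute to it.
\end{proof}

\subsection{Two a priori properties of the solutions}

\begin{lemma}\label{wedge}
For a solution, $\ell_i(X)>0$ except on the arcs belonging to $L_i$ and at the corners. In particular $X$ takes values in $W$, and maps interior points to the interior of $W$.
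\end{lemma}

\begin{proof}
The function $\ell_i(X)$ is harmonic and nonconstant. It vanishes on the arcs belonging to $L_i$, and its lower limit at each corner is nonnegative by Lemma~\ref{corner}. On the other arcs its inward derivative is nonpositive, by \eqref{acute}. By the maximum principle and Hopf's lemma, it cannot attain a minimum there or in the interior. The assertion follows.
\end{proof}

\begin{lemma}\label{xi}
Every solution satisfies $\xi\ge\frac16\min(x_m,y_m)$.
\end{lemma}

\begin{proof}
Write $x=x_m$, $y=y_m$, and parametrize $I_m$ by $z=-u$, $u>y$. There $|\tau|=T(u-y)^{a-1}M(u)\,du$, with
\[
M(u)=(1+\xi/u)^2(1+x/u)^{a-1}K(-u)=1+O(1/u).
\]
By \eqref{bdry} and Lemma~\ref{wedge}, $2\,d|X|=|\tau|-|\sigma|$ along $I_m$. By Lemma~\ref{corner}, $|X|$ vanishes at $u=y$, and $2|X|=Tu^a/a+o(1)$ as $u\to\infty$. Hence
\[
T\int_y^\infty(u-y)^{a-1}(M(u)-1)\,du=\int_{I_m}|\sigma|>0 ,
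\]
and $M(u)>1$ for some $u>y$. The numbers $(1-y_j/u)^{1-a}(1+x_j/u)^{-1-a}$ are less than $1$ and decrease with $j$. So their alternating product satisfies $K(-u)\le1$. Therefore $2\log(1+\xi/u)>(1-a)\log(1+x/u)$. Since $u\log(1+x/u)$ increases with $u$,
\[
2\xi>\tfrac12\,y\log(1+x/y)\ge\tfrac12\log2\cdot\min(x,y).\qedhere
\]
\end{proof}

\section{The limits of a sequence of solutions}\label{s3}

For $m\ge1$ we introduce the parameter
\begin{equation}\label{nu}
\nu=\frac{q^2\,y_m}{\Lambda^2\,x_m^{1+2a}} .
\end{equation}
In the gluing it will be the ratio between the sizes of two sheets. The aim of this section is the following result.

\begin{proposition}\label{compact}
Fix $m\ge1$, and consider a sequence of solutions along which $a$ converges in $(0,\frac12]$. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item[(A)] $(x,y,q)$ converges in $\cV_m$.
\item[(B)] $x_m\to\infty$, $\nu\to1$, $q(1-a)\to1$, and $(x',y')$ converges in $\cU_{m-1}$ to a solution of the problem of order $m-1$ with flux parameter $1$.
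\end{enumerate}
\end{proposition}

In this section we omit the index of the sequence and pass to subsequences freely. In statements about limits, $a$ and $q$ stand for their limiting values.

\subsection{Rescaled limits}
The \emph{marked points} are $0$, $\xi$, the $x_j$ and the $-y_j$. A \emph{frame} $(p,\delta)$ is a sequence of changes of variable $z=p+\delta\zeta$, with $p\in\R$ and $\delta>0$. It \emph{sees} a marked point if the $\zeta$-coordinate of that point stays bounded.

Let $M$ be the larger of the moduli of $\omega_\pm/d\zeta$ at $\zeta=i$. The forms $\omega_\pm/M$ converge, away from the limits $\zeta_l$ of the marked points seen, to constant multiples of forms
\[
\prod_l(\zeta-\zeta_l)^{\gamma_l}\,d\zeta .
\]
Here $\gamma_l$ is the sum of the exponents of the form at the points converging to $\zeta_l$. A form \emph{survives} if its limit is not zero. At least one form survives.

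The frame is \emph{bounded} if $X/M$ is bounded at $\zeta=i$. Then $X/M$ converges to a nonconstant harmonic map $X_\infty$ with values in $W$. It maps the limit arcs into their walls, and satisfies the same sign conditions on them as $X$. If a frame sees a corner whose limit differs from those of all other corners, then it is bounded. Indeed, each $\ell_i(X/M)$ then vanishes on a fixed interval.

\begin{lemma}\label{rule}
In a bounded frame, let $\gamma$ be the least exponent of a surviving form at a point $\zeta_0\in\R\cup\{\infty\}$. If only one surviving form has this exponent at $\zeta_0$, then $-1-a\le\gamma\le0$.
\end{lemma}

\begin{proof}
If $\gamma<-1$, then $X_\infty$ is asymptotic at $\zeta_0$ to a multiple of the power $\gamma+1$ of the local coordinate, or to its conjugate. This term covers a sector of angle $|\gamma+1|\pi$, which must fit in $W$. If $\gamma>0$, then $X_\infty(\zeta_0)$ lies on a wall, and $X_\infty-X_\infty(\zeta_0)$ is asymptotic to such a term. It covers an angle greater than $\pi$, so $X_\infty$ crosses that wall.
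\end{proof}

\subsection{The corners do not collide}

\begin{lemma}\label{collide}
The ratios $x_{j+1}/x_j$ and $y_{j+1}/y_j$, $1\le j<m$, and the ratio $\xi/x_{m-1}$ if $m\ge2$, stay bounded away from $1$.
\end{lemma}

\begin{proof}
Call a frame $(p,\delta)$ \emph{neutral} if $\delta=o(|p|)$, it is bounded, both forms survive, it sees an even number of corners, and for each form the exponents at the marked points seen add up to zero.

\emph{Step 1. If the lemma fails, there is a neutral frame.} Among the pairs of points in the statement whose ratio tends to $1$, take one at the least distance $\delta$. Let $p$ be its point of smaller modulus. In the frame $(p,\delta)$ the marked points seen have distinct limits, except possibly for $\xi$ and $x_m$. So the frame is bounded.

Suppose it sees $\xi$ but not $x_m$. Then it sees $x_{m-1}$, where $\sigma$ has exponent $1+a$. By Lemma~\ref{rule}, $\tau$ survives. At infinity, $(\sigma,\tau)$ grow like $(1,\zeta^2)\,d\zeta$ or like $(\zeta^{1+a},\zeta^{1-a})\,d\zeta$, according to the parity of the number of corners seen. Both cases contradict Lemma~\ref{rule}.

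So the frame sees $N\ge2$ consecutive corners, and it sees either both of $\xi,x_m$ or neither. Each form has a positive exponent at some finite limit point: either at one of two consecutive corners or, for $\tau$, at $\xi$. By Lemma~\ref{rule} neither form survives alone. If $N$ is odd, one of them grows like $\zeta^{1\pm a}d\zeta$ at infinity and the other decays, which again contradicts Lemma~\ref{rule}. So $N$ is even and the frame is neutral.

\emph{Step 2. From a neutral frame $(p,\delta)$ we get another one which sees more points.} Let $\delta'$ be the distance from $p$ to the nearest marked point that is not seen. Then $\delta\ll\delta'\le|p|$. For $C\delta\le|z-p|\le\delta'/2$, with $C$ large, both forms have modulus comparable to $(M/\delta)|dz|$. Hence $|X|\le C'(M/\delta)|z-p|$ there. It follows that the frame $(p,\delta')$ is bounded, that both forms survive and have exponent $0$ at the origin, and that $X_\infty(0)=0$.

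The limit arcs on the two sides of the origin belong to the same wall, say $L_i$. The function $\ell_{i+1}(X_\infty)$ is nonnegative, vanishes at the origin, and has nonpositive inward derivative there by \eqref{acute}. By Hopf's lemma it vanishes identically. Thus the two limit forms are proportional, and have equal exponents at every limit point.

We claim that the frame $(p,\delta')$ does not see $z=0$. Otherwise $\delta'$ is comparable to $|p|$. Consider the marked points with the same limit as $0$. If $\xi$ is one of them, that is, if $\xi=o(|p|)$, then $p<0$, because a positive $p$ is at most $x_{m-1}$. So $\xi=o(y_m)$, and Lemma~\ref{xi} shows that $x_m$ is one of them too. In all cases, \eqref{gauss} shows that the exponents of the two forms at this limit point are $-1\pm a$, or $0$ and $-2$. They are different, which proves the claim.

Hence $\delta'=o(|p|)$, and each limit point comes from a group of consecutive marked points on one side of $0$. If a group contains exactly one of $\xi\ne x_m$, its two exponents differ: for $(\sigma,\tau)$ they are $(0,2)$, $(1+a,1-a)$ or $(-1-a,a-1)$. For any other group the two exponents are opposite. Being equal, they vanish, and the group has an even number of corners. So $(p,\delta')$ is neutral.

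There are finitely many marked points, so Step 2 cannot be repeated forever. This contradiction proves the lemma.
\end{proof}

\subsection{The flux is bounded}

\begin{lemma}\label{flux}
The parameter $q$ is bounded along the sequence.
\end{lemma}

\begin{proof}
Suppose $q\to\infty$. Rescale $z$ so that $x_m=1$, keeping the names $S,T$ for the constants in \eqref{forms}. Then $\xi\to0$, and Lemma~\ref{xi} gives $\varepsilon:=\max(x_{m-1},y_m)\le6\xi$. With the normalization of Lemma~\ref{annulus}, for $2\varepsilon\le|z|<1$ we have
\[
\sigma=S(1-z)^{-1-a}\tilde K^{-1}dz,\qquad
\tau=T(1-\xi/z)^2(1-z)^{a-1}\tilde K\,dz,
\]
where $\tilde K^{\pm1}=1+O(\varepsilon/|z|)$.

The frame $(0,1)$ is bounded, and the proof of Lemma~\ref{corner} applies to its limit at $z=1$. So for fixed $\eta\in(0,1)$,
\[
2a|X(\eta)|=S(1-\eta)^{-a}+T(1-\eta)^a+o(S+T).
\]
The frame $(0,\varepsilon)$ is bounded by Lemma~\ref{collide}, so $|X(2\varepsilon)|\le C\big((S+T)\varepsilon+T\xi^2/\varepsilon\big)$. Integrating from $2\varepsilon$ to $\eta\le\frac12$, we get
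\[
|X(\eta)|\le C(S+T)\eta+CT\xi^2/\varepsilon ,
\]
with $C$ independent of $\eta$. For small $\eta$ the two estimates of $|X(\eta)|$ give $(S+T)\varepsilon\le CT\xi^2$.

The arcs $O_{m-1}$ and $I_m$ belong to the same wall. Computing on $|z|=\frac12$, Lemma~\ref{annulus} gives
\[
0=\Res\sigma+\Res\tau=T\big(-2\xi+(1-a)\xi^2\big)+O\big((S+T)\varepsilon\big).
\]
Hence $\xi\le C\xi^2$, which is impossible.
\end{proof}

\subsection{Clusters and necks}
We may now assume that $q$ converges. We divide the corners $x_j,-y_j$ into \emph{clusters}: two corners are in the same cluster if the ratio of their moduli has a limit in $(0,\infty)$. We order the clusters by modulus. The frame of a cluster is $(0,\delta)$, where $\delta$ is the modulus of one of its points. It is bounded by Lemma~\ref{collide}. The point $\xi$ is seen, with a nonzero limit, in the frame of the cluster of $x_m$.

Between consecutive clusters there is a long half-annulus, which we call an \emph{interior gap}. There are also two \emph{end gaps}, at $0$ and at $\infty$. In a gap, $dh$ is asymptotic to $f\,dz/z$, where the \emph{flux} $f$ is $1$ below $x_m$ and $q$ above $x_m$. There are two kinds of gaps.
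\begin{itemize}
\item In an \emph{axial} gap the two boundary arcs belong to different walls, and the forms behave like multiples of $z^{\pm a}dz/z$. The end gaps are axial.
\item In a \emph{lateral} gap the two arcs belong to the same wall, and the forms behave like multiples of $z^{\pm1}dz/z$.
\end{itemize}
The two gaps next to a cluster are of the same kind exactly when the cluster has an even number of points.

\begin{lemma}\label{types}
Each cluster is of one of the following types.
\begin{itemize}
\item[(c)] Both forms survive. Both gaps are axial, and $X_\infty\to\infty$ towards each.
\item[(xy)] One form survives. The cluster is $\{x_i,-y_j\}$, and both gaps are lateral.
\item[(x)] One form survives. The cluster is $\{x_i\}$. One gap is lateral and the other is axial, and $X_\infty\to0$ towards the axial one.
\item[(y)] One form survives. The cluster is $\{-y_j\}$. One gap is lateral and the other is axial, and $X_\infty\to\infty$ towards the axial one.
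\end{itemize}
In the last three cases, let $\zeta$ be the coordinate $z/\delta$ or $\delta/z$ which vanishes towards a given lateral gap. Let $1/\kappa$ and $-1/\kappa'$ be the limit positions of the corners, with $\kappa=0$ in type {\rm(y)} and $\kappa'=0$ in type {\rm(x)}. Then the limit of the surviving form is a multiple of $(1+\kappa'\zeta)^{a-1}(1-\kappa\zeta)^{-1-a}d\zeta$, and
\begin{equation}\label{sheet}
|X_\infty|=\mathrm{const}\cdot\left|\frac{1+\kappa'\zeta}{1-\kappa\zeta}\right|^a .
\end{equation}
\end{lemma}

\begin{proof}
At the point $0$ or $\infty$ of the frame, the two exponents are $-1\pm a$ if the gap is axial, and $0,-2$ if it is lateral. By Lemma~\ref{rule}, a form with exponent $-2$ does not survive. This gives (c) when both forms survive.

Suppose only one form survives. By Lemma~\ref{rule} it has no positive exponent. In particular it is not $\tau$ if the cluster contains $x_m$. It has exponent $-1-a$ at each $x_i$ of the cluster and $a-1$ at each $-y_j$. Since the signs alternate, there is at most one corner of each sort. The exponents on $\R\cup\{\infty\}$ add up to $-2$. Together with the parity rule for the gaps, this determines the exponents at $0$ and $\infty$, and gives the three types. Formula \eqref{sheet} follows by integration, since $X_\infty$ has no constant term at a corner.
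\end{proof}

Consider a lateral gap, with flux $f$, between clusters of scales $\delta_-\ll\delta_+$. The subscripts $-$ and $+$ refer to the lower and the upper cluster. Put $\zeta_-=\delta_-/z$, $\zeta_+=z/\delta_+$ and $\varepsilon=\delta_-/\delta_+$. Normalized as in Lemma~\ref{annulus}, the two forms can be written in the gap as
\begin{equation}\label{neck}
c_-\,\zeta_-\,A_-(\zeta_-)B_+(\zeta_+)\frac{dz}z,\qquad
c_+\,\zeta_+\,B_-(\zeta_-)A_+(\zeta_+)\frac{dz}z .
\end{equation}
Here $c_\pm>0$, and $A_\pm,B_\pm$ collect the factors coming from the marked points above, respectively below, the gap. They are holomorphic, equal $1$ at $0$, and converge on a fixed disk. The sum of the two residues is
\begin{equation}\label{res}
\varepsilon\big(c_-B_+'(0)+c_+B_-'(0)+o(c_-+c_+)\big).
\end{equation}

\begin{lemma}\label{bal}
Let $f_\pm$ be the flux in the other gap of each of the two clusters, and let $\mu_\pm=\kappa_\pm/(\kappa_\pm+\kappa'_\pm)$. Then
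\begin{equation}\label{radii}
\frac{c_-}{c_+}\longrightarrow\frac{\kappa_-+\kappa_-'}{\kappa_++\kappa_+'},
\end{equation}
and
\begin{equation}\label{balance}
(1-a)f=f_-\mu_-+f_+\mu_+ .
\end{equation}
\end{lemma}

\begin{proof}
The first form in \eqref{neck} is the one that survives in the lower cluster, and the second survives in the upper cluster. By \eqref{sheet}, at a fixed small $\zeta_\pm=\eta>0$,
\[
|X|=\frac{c_\pm}{2a(\kappa_\pm+\kappa'_\pm)}\big(1+O(\eta)+o(1)\big).
\]
Between these two points $X$ varies by at most $C\eta(c_-+c_+)$. Since $\eta$ is arbitrary, \eqref{radii} follows.

The product of the two forms is $dh^2$. So in the limit, on each side,
\[
A_\pm=(1+\kappa_\pm'\zeta)^{a-1}(1-\kappa_\pm\zeta)^{-1-a},\qquad
A_\pm B_\pm=\left(\frac{1-(f_\pm/f)\kappa_\pm\zeta}{1-\kappa_\pm\zeta}\right)^2 .
\]
This gives $B_\pm'(0)=(\kappa_\pm+\kappa_\pm')\big(1-a-2\mu_\pm f_\pm/f\big)$. The expression \eqref{res} vanishes by Lemma~\ref{annulus}. Inserting \eqref{radii}, we obtain \eqref{balance}.
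\end{proof}

\begin{proof}[Proof of Proposition~\ref{compact}]
A cluster of type (x) has $\mu=1$. By \eqref{balance}, the flux in its lateral gap is greater than the flux in its axial gap. So the only possible cluster of type (x) is $\{x_m\}$, with its lateral gap above it and its axial gap below it.

Next, every interior axial gap is the axial gap of a cluster of type (x). Indeed, if the lower cluster is not of type (x), then its limit tends to $\infty$ towards the gap. So the form behaving like $z^a\,dz/z$ survives in it. At the upper end of the gap this form is then much larger than the other one. Hence it is the only one to survive in the upper cluster, where it has exponent $a-1$ at $0$. By Lemma~\ref{types} the upper cluster is of type (x).

Call \emph{block} a maximal chain of clusters joined by lateral gaps. A block with no cluster of type (x) is either one cluster of type (c), or a chain of types (y), (xy), \dots, (xy), (y). In the second case it contains two more points $-y_j$ than points $x_j$.

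Suppose there is no cluster of type (x). Then there is only one block. It contains $m$ points of each sort, so it is a cluster of type (c). At its scale $\delta$ we have $|G|\asymp\delta^a$, and both forms survive. Hence $\delta$ is bounded away from $0$ and $\infty$. With Lemmas~\ref{collide} and~\ref{flux}, this gives (A).

Suppose $\{x_m\}$ is a cluster of type (x). The next cluster contains no $x_j$, so it is of type (y). Its upper gap is axial, so it is the end gap, and this cluster is $\{-y_m\}$. If $m\ge2$, the other corners form one block with $m-1$ points of each sort. As before it is a cluster of type (c) with $\delta\asymp1$. So $(x',y')$ converges in $\cU_{m-1}$ and $x_m\to\infty$. The forms converge to those of order $m-1$, so the limit is a solution. If $m=1$, then $x_1\to\infty$ because only $\omega_+$ survives in the frame of $\{x_1\}$.

In the gap between $x_m$ and $y_m$, take $\delta_-=x_m$ and $\delta_+=y_m$. By \eqref{forms} and \eqref{nu},
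\begin{equation}\label{cpm}
c_-=\Lambda x_m^a,\qquad c_+=\nu\Lambda x_m^a .
\end{equation}
So \eqref{radii} gives $\nu\to1$, and \eqref{balance} gives $(1-a)q\to1$. This is (B).
\end{proof}

\section{The embeddedness of the solutions}\label{s4}

In this section $q=1$. We use the coordinate $t+is=\log z$ on the strip $0\le s\le\pi$. The immersion is $\mathbf X=(X,t)$, and
\begin{equation}\label{level}
\partial_sX=i\,e^{i\theta}\cosh(\log|G|).
\end{equation}

\begin{definition}
A solution is \emph{embedded} if $\mathbf X$ is injective on $H\setminus\{0,x_1,\dots,x_m\}$.
\end{definition}

Equivalently, $X$ is injective on each segment $\{t=\mathrm{const}\}$. By \eqref{level}, $X$ is injective on any part of such a segment along which $\theta$ stays in an open interval of length $\pi$.

\subsection{Small angles}

\begin{lemma}\label{gap}
For each $m$ there are $c,a_1>0$ such that every solution with $q=1$ and $a\le a_1$ satisfies $\log(x_{j+1}/x_j)\ge c$ for $1\le j<m$.
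\end{lemma}

\begin{proof}
Otherwise there is a sequence of solutions with $a\to0$ and $x_{j+1}/x_j\to1$ for some $j$. Among such pairs take one at the least distance $\delta$, and consider the frame $(x_j,\delta)$. It sees $N\ge2$ corners, with distinct limits. At these, each limit form has alternately exponents $-1$ and $1$.

Each function $\ell_i(X/M)$ vanishes on a fixed interval, so it converges to a harmonic function $u_i\ge0$. Since $n_1\to-n_0$, the sum $u_0+u_1$ is constant. Thus $u_0$ is bounded. It is one half of the imaginary part of a primitive of the sum of the limit forms. These are real and have the same sign on the real axis, so $u_0$ is not constant, and $u_0+u_1>0$.

At a limit corner, $u_0$ vanishes on one side and $u_1$ on the other. So they are not continuous there, and the form with a pole at that corner survives. As $N\ge2$, both forms survive. Then $u_0$ grows at infinity like $\Im\zeta$ if $N$ is even, and like $\Im\zeta^2$ if $N$ is odd. This contradicts its boundedness.
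\end{proof}

\begin{proposition}\label{small}
For each $m$, if $a$ is small enough, every solution with $q=1$ is embedded.
\end{proposition}

\begin{proof}
Fix $t$, and let $J=(\log x_j,\log x_{j+1})$ be an interval whose closure contains $t$. By Lemma~\ref{gap} it has length at least $c$. So the harmonic measure $\omega$ of $J\times\{0\}$ in the strip satisfies, at $t+is$,
\[
\omega\ge\frac1{2\pi}\int_0^{c/2}\frac{\sin s\,du}{\cosh u-\cos s}
=\frac1\pi\arctan\Big(\tanh\frac c4\,\cot\frac s2\Big)
\ge\frac12\tanh\frac c4\,\Big(1-\frac s\pi\Big).
\]
For small $a$ this gives $(1+a)\omega>a(1-s/\pi)$ for $0<s<\pi$. We now use \eqref{theta}. If $j$ is even,
\[
0<\theta\le(1+a)\pi\Big(1-\frac s\pi-\omega\Big)+s<\pi .
\]
If $j$ is odd,
\[
\pi+\alpha>\theta\ge(1+a)\pi\omega+as>\alpha .
\]
In both cases $X$ is injective on the segment.
\end{proof}

\subsection{The variation of the angle}

\begin{proposition}\label{clopen}
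In the set of solutions with $q=1$ and $a\in(0,\frac12]$, the embedded ones form an open and closed subset.
\end{proposition}

\begin{proof}
\emph{Openness.} Suppose non-embedded solutions converge to a solution $\mathbf X$. Take distinct points $p_1^n,p_2^n$ at the same height $t_n$ with the same image. For large $|t|$, uniformly in $n$, the oscillation of $\theta$ on a segment is less than $\pi$. So $t_n$ is bounded, and we may assume $p_i^n\to p_i$.

Suppose $p_1=p_2$. Near a point which is not a corner, $\theta$ has small oscillation. Near a corner, $\theta$ is a continuous function plus $\pm(1\pm a)$ times the polar angle about the corner, with uniform estimates in $n$. This angle varies by at most $\pi/2$ along a segment $\{t=\mathrm{const}\}$. So $\theta$ varies by at most $3\pi/4+o(1)$ between $p_1^n$ and $p_2^n$, which is impossible.

Hence $p_1\ne p_2$. At most one of these points is an $x_j$. If one is, then $X\to\infty$ along that sequence and stays bounded along the other, which is impossible. So $\mathbf X(p_1)=\mathbf X(p_2)$, and $\mathbf X$ is not embedded.

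\emph{Closedness.} Suppose embedded solutions converge to a solution with $\mathbf X(p_1)=\mathbf X(p_2)$, where $p_i=t_0+is_i$ and $s_1<s_2$. By Lemma~\ref{wedge}, either both points are interior, or they lie on arcs belonging to the same wall. In the second case we extend the surfaces near $p_1$ and $p_2$ by reflection in the vertical plane over that wall, which they meet orthogonally.

Two minimal disks through a point either coincide near it, or meet transversally at points arbitrarily close to it \cite[Theorem 7.3]{CM}. A transversal intersection persists in the approximating surfaces, and by symmetry it can be taken on the side of the wedge. This is excluded. So the two disks coincide.

The resulting local identification is conformal or anticonformal, and it preserves $t$. So it is $s\mapsto s+s_2-s_1$ or $s\mapsto s_1+s_2-s$. In the boundary case it is the latter, since it preserves the side of the wall. By analyticity, $X$ is invariant under this map wherever both points lie in the strip. In the first case an interior point is then mapped to a wall, against Lemma~\ref{wedge}. In the second case $\partial_sX=0$ at $s=(s_1+s_2)/2$, against \eqref{level}.
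\end{proof}

\section{The matching of the pieces}\label{s5}

\subsection{The gluing of a new sheet}
We fix $a$ and study the period map near the degeneration (B). There the disk consists of three pieces: a disk of order $m-1$, an almost flat sheet continuing its top end, and a new almost flat sheet. The two sheets are joined by half a catenoidal neck, far from the axis. We use $(x',y',x_m,\nu,q)$ as coordinates, with $y_m$ given by \eqref{nu}. We write $\cP_{m-1}(x',y')$ for the period map of order $m-1$ with flux parameter $1$.

\begin{proposition}\label{glue}
Let $(x',y',\nu,q)$ range over a compact subset of $\cU_{m-1}\times(0,\infty)\times[1,\infty)$. After composing $\cP_m$ with a fixed linear isomorphism and multiplying its components by positive continuous functions, it converges uniformly as $x_m\to\infty$ to
\begin{equation}\label{limit}
\big(\cP_{m-1}(x',y'),\ (1-a)(1+\nu)-2\nu/q,\ 1-\nu\big).
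\end{equation}
\end{proposition}

\begin{proof}
By \eqref{nu}, $y_m/x_m\to\infty$. On compact sets of the $z$-plane minus the corners, the forms converge to those of order $m-1$. So the periods of $O_j$ and $I_j$, $1\le j\le m-1$, converge to $\cP_{m-1}(x',y')$.

In the region $x_m<|z|<y_m$ the forms $\sigma,\tau$ are given by \eqref{neck} and \eqref{cpm}. By \eqref{forms}, in the limit
\[
\begin{aligned}
A_-&=(1-\zeta)^{-1-a},& B_-&=(1-\zeta/q)^2(1-\zeta)^{a-1},\\
A_+&=(1+\zeta)^{a-1},& B_+&=(1+\zeta)^{1-a}.
\end{aligned}
\]
By Lemma~\ref{annulus} and \eqref{res}, the periods of $O_m$ and $I_{m-1}$ differ by
\[
\pm\frac\pi2\,\frac{x_m}{y_m}\,\Lambda x_m^a\Big((1-a)+\nu\big(1-a-2/q\big)+o(1)\Big).
\]
This gives the second component.

It remains to compare $O_{m-1}$ and $I_m$, which belong to the same wall $L_{m-1}$. Put $R=\Lambda x_m^a/(2a)$. In the frames $(0,x_m)$ and $(0,y_m)$ only $\sigma$, respectively $\tau$, survives, since the other form is $O(x_m^{-a})$. Up to translations and isometries of the plane, $X/R$ converges in these frames to
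\[
\Big(\frac{\zeta}{1-\zeta}\Big)^a\qquad\text{and}\qquad\nu(1+\zeta)^a ,
\]
where $\zeta$ is the coordinate of the frame. By \eqref{bdry}, each limit covers a translate of $W$. The arcs $O_{m-1}$ and $I_m$ go to the edges parallel to $L_{m-1}$. The neck corresponds to $\zeta=\infty$ in the first frame and to $\zeta=0$ in the second. It goes to the other edge, at distance $1$, respectively $\nu$, from the vertex.

By \eqref{neck}, $X/R$ varies by $O(\eta)$ on $\{x_m/\eta\le|z|\le\eta y_m\}$, for any small $\eta$. So the value of $\ell_{m-1}(X)$ at the middle of the neck exceeds the period of $O_{m-1}$ by $R(\sin\alpha+o(1))$, and exceeds that of $I_m$ by $R(\nu\sin\alpha+o(1))$. The difference of these two periods, divided by $R\sin\alpha$, converges to $1-\nu$.
\end{proof}

\subsection{The deformation of the flux}
Case (B) of Proposition~\ref{compact} cannot occur with $q=1$. So the zero set of $\cP_m(a,\cdot,\cdot,1)$ in $\cU_m$ is compact, and this map has a degree $d_m(a)$ modulo $2$, see Appendix A. As $\cU_0$ is a point, we set $d_0(a)=1$.

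\begin{proposition}\label{degree}
We have $d_m(a)=1$ for all $m\ge0$ and all $a\in(0,\frac12]$.
\end{proposition}

\begin{proof}
Let $m\ge1$. Choose a relatively compact open set $N'\subset\cU_{m-1}$ containing all the zeros of $\cP_{m-1}$. Choose also a relatively compact open neighbourhood $N''$ of $(1,1/(1-a))$ in $(0,\infty)\times(1,\infty)$. By Proposition~\ref{compact}, for large $L$ the solutions with $x_m\le L$ form a compact subset of $\cV_m$, and those with $x_m\ge L$ have $(x',y',\nu,q)\in N'\times N''$.

The region $\cV_m\cap\{x_m\le L\}$ has two boundary faces, $\{q=1\}$ and $\{x_m=L\}$, and their common edge contains no solution. So $\cP_m$ has the same degree on the two faces. On the first face the degree is $d_m(a)$.

On the second face, by Proposition~\ref{glue}, it is the degree of \eqref{limit} on $N'\times N''$ once $L$ is large. The last two components of \eqref{limit} depend only on $(\nu,q)$. Their only zero is $(1,1/(1-a))$, and it is nondegenerate. So this degree is $d_{m-1}(a)$, and the result follows by induction.
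\end{proof}

\subsection{The proof of Theorems~\ref{th1} and~\ref{th2}}
Fix $m\ge1$ and $k\ge2$. Choose $a_0<1/k$ so small that Proposition~\ref{small} applies at $a_0$. By Proposition~\ref{compact}, the set $Z$ of solutions with $q=1$ and $a\in[a_0,\frac12]$ is compact. By Proposition~\ref{clopen}, the subset $Z^+$ of embedded solutions is compact and open in $Z$.

Let $\mathcal O$ be an open subset of $[a_0,\frac12]\times\cU_m$ with $\mathcal O\cap Z=Z^+$. The degree of $\cP_m(a,\cdot,\cdot,1)$ on the slice of $\mathcal O$ at $a$ does not depend on $a$. At $a_0$ all solutions are embedded, so it equals $d_m(a_0)=1$. Hence there is an embedded solution for $a=1/k$.

Its image is an embedded minimal disk in $W\times\R$. The interior of the disk lies in the interior of the wedge, and the disk meets the two faces orthogonally along its arcs. The reflections in the faces generate a group of order $2k$ with fundamental domain $W\times\R$. So the union $\Sigma$ of the $2k$ copies of the disk is connected and has no self-intersections. It is smooth across the arcs by Schwarz reflection.

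At a corner, $2k$ copies meet, and a conformal coordinate on their union is $\eta=\zeta^{1/k}$, where $\zeta$ is the local coordinate in $H$. A form with exponent $\gamma$ has order $k(\gamma+1)-1$ in $\eta$. The orders of the Weierstrass data are therefore as follows.
\[
\begin{array}{c|c|c|l}
\text{corner}&\text{orders of }\omega_\pm&\text{order of }dh&\\ \hline
-y_j&0,\ 2k-2&k-1&\text{regular point}\\
x_j&-2,\ 2k&k-1&\text{embedded planar end}\\
0,\ \infty&-2,\ 0&-1&\text{embedded catenoidal end}
\end{array}
\]
So $\Sigma$ is a complete, properly embedded minimal surface with finite total curvature, two catenoidal ends and $m$ planar ends.

The compactification of $\Sigma$ is orientable, since the two copies along any arc can be given opposite orientations. It is made of $2k$ polygons, with $k(2m+2)$ edges and $2m+2$ vertices in all. Its Euler characteristic is
\[
2k-k(2m+2)+2m+2=2-2(k-1)m ,
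\]
so its genus is $(k-1)m$. This proves Theorem~\ref{th2}. Taking $k=2$ and $m=g$, we obtain Theorem~\ref{th1}. \qed

\section*{Appendix A}

A continuous map $F$ from an open subset of $\R^N$ to $\R^N$ with compact zero set has a Brouwer degree at $0$, which we reduce modulo $2$. We used the following standard facts \cite{D,Mi}.
\begin{enumerate}
\item The degree depends only on $F$ near its zero set, and it is $0$ if $F$ has no zero. It is $1$ if $F$ has exactly one zero and this zero is nondegenerate. It is multiplicative for product maps.
\item The degree is unchanged by changes of coordinates, by linear isomorphisms of $\R^N$, and by multiplying the components by positive functions. On a bounded open set whose boundary contains no zero, it is unchanged by uniformly small perturbations.
\item If $F$ is defined on an $(N+1)$-dimensional manifold with boundary and has compact zero set, then its restriction to the boundary has degree $0$. In particular, the degree is constant along a homotopy whose total zero set is compact.
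\end{enumerate}

\begin{thebibliography}{99}
\bibitem{CM} T.H. Colding and W.P. Minicozzi II, \emph{A course in minimal surfaces}, Grad. Stud. Math. 121, Amer. Math. Soc., 2011.
\bibitem{C} C.J. Costa, Example of a complete minimal immersion in $\R^3$ of genus one and three embedded ends, \emph{Bol. Soc. Brasil. Mat.} 15 (1984), 47--54.
\bibitem{D} K. Deimling, \emph{Nonlinear functional analysis}, Springer, 1985.
\bibitem{HMR} L. Hauswirth, F. Morabito and M.M. Rodr\'\i guez, An end-to-end construction for singly periodic minimal surfaces, arXiv:0807.0973.
\bibitem{HP} L. Hauswirth and F. Pacard, Higher genus Riemann minimal surfaces, \emph{Invent. Math.} 169 (2007), 569--620.
\bibitem{HK} D. Hoffman and H. Karcher, Complete embedded minimal surfaces of finite total curvature, in \emph{Geometry V}, Encyclopaedia Math. Sci. 90, Springer, 1997, 5--93.
\bibitem{HM1} D. Hoffman and W.H. Meeks III, A complete embedded minimal surface in $\R^3$ with genus one and three ends, \emph{J. Differential Geom.} 21 (1985), 109--127.
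\bibitem{HM2} D. Hoffman and W.H. Meeks III, Embedded minimal surfaces of finite topology, \emph{Ann. of Math.} 131 (1990), 1--34.
\bibitem{K} N. Kapouleas, Complete embedded minimal surfaces of finite total curvature, \emph{J. Differential Geom.} 47 (1997), 95--169.
\bibitem{LR} F.J. L\'opez and A. Ros, On embedded complete minimal surfaces of genus zero, \emph{J. Differential Geom.} 33 (1991), 293--300.
\bibitem{MPT} W.H. Meeks III, J. P\'erez and G. Tinaglia, Constant mean curvature surfaces, arXiv:1605.02512.
\bibitem{Mi} J. Milnor, \emph{Topology from the differentiable viewpoint}, Univ. Press of Virginia, 1965.
\bibitem{R} A. Ros, Compactness of spaces of properly embedded minimal surfaces with finite total curvature, \emph{Indiana Univ. Math. J.} 44 (1995), 139--152.
\bibitem{T} M. Traizet, An embedded minimal surface with no symmetries, \emph{J. Differential Geom.} 60 (2002), 103--153.
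\bibitem{WW} M. Weber and M. Wolf, Teichm\"uller theory and handle addition for minimal surfaces, \emph{Ann. of Math.} 156 (2002), 713--795.
\bibitem{W} M. Wohlgemuth, Minimal surfaces of higher genus with finite total curvature, \emph{Arch. Rational Mech. Anal.} 137 (1997), 1--25.
\bibitem{Y} R. Yol, Dihedralization of minimal surfaces in $\R^3$, preprint, 2023.
\end{thebibliography}

\end{document}
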